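\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{The $K(\pi,1)$ Conjecture for Rational Function Fields\\ over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

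\section{Introduction}

\subsection{Motivic cohomology and extensions of Tate motives}

Beilinson \cite{Be} predicted that the rational motivic cohomology groups of a field are the Ext groups in an abelian category of mixed Tate motives. Levine \cite{L93} constructed this category for fields satisfying the Beilinson--Soul\'e vanishing conjecture. The claim that it has the predicted Ext groups is a separate problem, known as the \emph{$K(\pi,1)$ conjecture}, see \cite{BK}, \cite{L10}. It underlies Goncharov's program \cite{G95} of computing algebraic $K$-theory as the cohomology of a Lie coalgebra.

For number fields the conjecture holds because there is no motivic cohomology above degree one. It also holds for the line over a number field with some \emph{rational} points removed, and hence for $\overline{\Q}(t)$, see \cite{L10}. For general fields there are comparison theorems for polylogarithmic complexes in a limited range. Weight two is due to Suslin \cite{Su} and weight three to Kupers, Rudenko and Sierra \cite{KRS1}. The degree next to Milnor $K$-theory was treated by Rudenko \cite{R} and Bolbachan \cite{Bol}. To our knowledge, number fields were the only finitely generated fields of characteristic zero for which the conjecture was known.

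We prove the conjecture, in all weights and degrees, for $k(t)$, where $k$ is any number field. The method comes from \cite{R}. There the filtration of $k(t)$ by the degrees of closed points, which goes back to Milnor \cite{M} and Bass and Tate \cite{BT}, is extended to dilogarithms by lifting their arguments from a residue field to polynomials of small degree. We apply this lifting to whole motivic fundamental groupoids. A recent theorem of Kupers, Rudenko and Sierra \cite{KRS2} guarantees that these groupoids generate all mixed Tate motives over the residue field.

\subsection{Main definitions and results}

For a regular scheme $X$ let $\DT(X)$ be the triangulated category generated by the Tate objects $\Q(n)$ inside the category of rational motives over $X$, see \cite{CD}. Suppose that $X$ is connected and satisfies the Beilinson--Soul\'e conjecture. Then the iterated extensions of the $\Q(n)$ form an abelian category $\MT(X)$. It is the category of finite-dimensional graded representations of a graded pro-unipotent group $U_X$. We denote the Lie coalgebra of $U_X$ by $\cL_X$. For $M,N\in\MT(X)$ there are comparison maps
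\begin{equation}\label{comp}
\Ext^i_{\MT(X)}(M,N)\lra \Hom_{\DT(X)}(M,N[i]).
\end{equation}

\begin{conjecture}[Beilinson]\label{conj}
If $X$ is the spectrum of a field, all the maps \eqref{comp} are isomorphisms.
\end{conjecture}

Let $k$ be a number field. For a closed point $P\in\A^1_k$ let $f_P\in k[t]$ be its monic equation and $k_P$ its residue field. For any set $S$ of closed points put
$$
X_S=\Spec k[t][f_P^{-1}:P\in S].
$$
These schemes satisfy the Beilinson--Soul\'e conjecture, see Section \ref{lines}. We write $U_S$ and $U_P$ for the groups attached to $X_S$ and $\Spec k_P$. Call $S$ \emph{saturated} if together with any point it contains all points of smaller degree.

\begin{theorem}\label{main}
Let $k$ be a number field and let $S$ be saturated. Then all the maps \eqref{comp} are isomorphisms for $X=X_S$. In particular, Conjecture \ref{conj} holds for $k(t)$. It also holds for $k(t)$ when $k$ is an infinite algebraic extension of $\Q$.
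\end{theorem}

The group $\Ext^i_{\MT(X)}(\Q(0),\Q(n))$ is the weight $n$ part $H^i(\cL_X)_n$ of the cohomology of the Chevalley--Eilenberg complex. Thus Theorem \ref{main} and the sequence \eqref{milnor} below give the following statement. Its second part is an analogue, in every degree, of the main exact sequence of \cite{R}.

\begin{corollary}\label{C1}
Let $k$ be a number field. Then
$$
H^1(\cL_{k(t)})_n\cong K_{2n-1}(k(t))_\Q\quad(n\ge1),\qquad
H^2(\cL_{k(t)})_n\cong K_{2n-2}(k(t))_\Q\quad(n\ge2),
$$
and $H^i(\cL_{k(t)})=0$ for $i\geq3$. For all $i$ and $n$ there is an exact sequence
$$
0\lra H^i(\cL_k)_n\lra H^i(\cL_{k(t)})_n\lra\bigoplus_{P\in\A^1_k}H^{i-1}(\cL_{k_P})_{n-1}\lra0 .
$$
\end{corollary}

Unlike $U_k$, the group $U_{k(t)}$ is not free. Our proof presents it as a transfinite tower of extensions by free groups.

\begin{corollary}\label{C2}
Suppose that $P\notin S$ and that $S$ contains all points of degree less than $\deg P$. Then $U_P$ is a closed subgroup of $U_S$. The map $U_{S\cup\{P\}}\to U_S$ is surjective, and its kernel $N$ is a free pro-unipotent group with
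$$
H^1(N,\Q)_n\cong\cO(U_S)^{U_P}_{n-1}.
$$
\end{corollary}

Here $\cO(U_S)$ is the graded algebra of functions, on which $U_P$ acts by translations. If $S$ consists exactly of the points of degree less than $\deg P$ and $n=2$, the right-hand side is the space $B_P$ of \cite{R}.

The same argument applies to Milnor $K$-theory. It gives a rational counterpart, in one more dimension, of Positselski's theorem \cite{P14} that the Milnor ring of a global field modulo a prime is Koszul.

\begin{theorem}\label{koszul}
For a number field $k$ the algebra $K^M_*(k(t))_\Q$ is Koszul.
\end{theorem}

\begin{remark}
One cannot prove Theorem \ref{main} by exhausting $\Spec k(t)$ with open subsets of the line. In fact, its conclusion is false for \emph{every} finite $S$ containing a point $P$ of degree greater than one. The group $\Ext^2(\Q(0),\Q(2))$ is spanned by products of two units on $X_S$. The residues of these products at $P$ span a finite-dimensional subspace of $(k_P^\times/k^\times)_\Q$. This space is infinite-dimensional, and $H^2(X_S,\Q(2))$ maps onto it by \eqref{milnor}.
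\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj} for function fields of other curves, including conics without rational points. Nor do we prove that $\cL_{k(t)}$ is spanned by multiple polylogarithms with arguments in $k(t)$.
\end{remark}

\subsection{The structure of the article}

Section \ref{S2} states the known results that we use. In Section \ref{S3} we filter by degree and reduce Theorem \ref{main} to Lemmas \ref{L1} and \ref{L2}. The first lemma, proved in Section \ref{S4}, lifts motives from a closed point to the line. The second, proved in Section \ref{S5}, describes the effect of removing that point. Corollary \ref{C2} and Theorem \ref{koszul} are proved in Section \ref{S6}.

\subsection{Notations and conventions}

All coefficients are rational, and $A_\Q=A\otimes\Q$. A point of the line is always a closed point. By weight we mean the index of the Tate twist, so the component $\cO(U)_m$ contributes copies of $\Q(-m)$ to the regular representation. We identify a field with its spectrum.

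\section{Known results on mixed Tate motives}\label{S2}

\subsection{Tate categories}

The following setting covers both Theorem \ref{main} and Theorem \ref{koszul}.

\begin{definition}
A \emph{Tate category} is a $\Q$-linear tensor triangulated category $\cD$ generated, as a triangulated category, by the tensor powers $\Q(n)$, $n\in\mathbb Z$, of an even invertible object. Writing $H^i(M)=\Hom(\Q(0),M[i])$, we require that $H^0(\Q(0))=\Q$ and that
$$
H^i(\Q(n))=0\quad\text{unless $i=n=0$ or $i,n>0$.}
$$
\end{definition}

By \cite[\S1]{L93}, a Tate category has a bounded $t$-structure whose heart $\cM$ consists of the iterated extensions of the $\Q(n)$. The heart is the category of finite-dimensional graded representations of a graded pro-unipotent group $U$, with $\cO(U)_0=\Q$ and $\cO(U)_m=0$ for $m<0$. The comparison maps \eqref{comp} are bijective for $i\leq1$.

By a \emph{functor of Tate categories} $\cD\to\cD'$ we mean a triangulated tensor functor preserving $\Q(1)$. It is $t$-exact and preserves the lengths of objects of the heart. On the hearts it is restriction along a homomorphism $U'\to U$.

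\subsection{Punctured lines}\label{lines}

By Borel's theorem \cite{Bo}, a number field $E$ has $H^i(E,\Q(n))=0$ unless $i=n=0$, or $i=1$ and $n>0$. In the latter case the group is $K_{2n-1}(E)_\Q$. Hence $\DT(E)$ is a Tate category and $U_E$ is free, see \cite[\S\S1--2]{DG}.

We use three standard properties of rational motives \cite{CD}.

\emph{Localization and purity.} Let $P\notin S$, and let $j\colon X_{S\cup\{P\}}\to X_S$ and $\iota\colon P\to X_S$ be the inclusions. There is a long exact sequence, natural in $M\in\DT(X_S)$,
\begin{equation}\label{loc}
\cdots\to H^{i-2}(\iota^*M(-1))\to H^i(M)\to H^i(j^*M)\to H^{i-1}(\iota^*M(-1))\to\cdots
\end{equation}

\emph{Continuity.} If $S$ is a filtered union of sets $S_\alpha$, then $\DT(X_S)$ is the colimit of the categories $\DT(X_{S_\alpha})$. The same holds for a filtered union of fields.

\emph{Homotopy invariance.} Together with the first two properties it gives exact sequences
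\begin{equation}\label{milnor}
0\lra H^i(k,\Q(n))\lra H^i(X_S,\Q(n))\lra\bigoplus_{P\in S}H^{i-1}(k_P,\Q(n-1))\lra0 .
\end{equation}
For finite $S$, injectivity on the left follows by restricting to a rational point of $X_S$. In particular, $\DT(X_S)$ is a Tate category.

\subsection{Motivic paths}\label{paths}

Let $X$ be a number field or one of the schemes $X_S$. Let $a,b,s_1,\dots,s_r$ be functions on $X$ whose pairwise differences are units. Let $Y\subset\A^1_X$ be the complement of the sections $s_1,\dots,s_r$. In the fibre power $Y^n$, $n\geq1$, consider the divisors
$$
Z_0=\{y_1=a\},\qquad Z_m=\{y_m=y_{m+1}\}\quad(0<m<n),\qquad Z_n=\{y_n=b\}.
$$
Define $\Pi_n(Y;a,b)$ to be the motive of the complex of smooth $X$-schemes
$$
\cdots\lra\coprod_{l<m}Z_l\cap Z_m\lra\coprod_mZ_m\lra Y^n,
$$
with $Y^n$ in cohomological degree $n$ and with alternating sums of inclusions as differentials. Every nonempty intersection is a fibre power of $Y$, and the motive of $Y$ is $\Q(0)\oplus\Q(1)[1]^{\oplus r}$. Therefore $\Pi_n(Y;a,b)\in\DT(X)$. The construction commutes with base change.

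Suppose that $X$ is a number field $E$. By a theorem of Beilinson, the Betti realization of $\Pi_n(Y;a,b)$ is concentrated in degree zero. It is the vector space spanned by homotopy classes of paths from $a$ to $b$, modulo the $(n+1)$-st power of the augmentation ideal. So $\Pi_n(Y;a,b)\in\MT(E)$. The colimit of the duals of these motives is the algebra of functions on the motivic path torsor $\pi_1(Y;a,b)$.

The path torsors form a groupoid, which extends to rational tangential base points. For a tangential base point $x$ the local monodromy $\Q(1)\to\pi_1(Y;x,x)$ is a morphism of motives. For these facts see \cite{G01} and \cite[\S\S3--5]{DG}. We regard the torsors as schemes over $\Q$ with an action of $U_E$.

\begin{theorem}[Kupers, Rudenko, Sierra \cite{KRS2}]\label{KRS}
Let $E$ be a number field. The group $U_E$ acts faithfully on the collection of torsors $\pi_1(\A^1_E\setminus\Sigma;x,y)$. Here $\Sigma\subset E$ is finite, and $x,y$ are rational base points, possibly tangential.
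\end{theorem}

The formulation in \cite{KRS2} is that the motivic realization from the Goncharov Lie coalgebra of $E$ to $\cL_E$ is an isomorphism. We need only its surjectivity, which says that motivic correlators with arguments in $E$ span $\cL_E$. Correlators are classes of matrix coefficients of the action on the torsors above. So these coefficients generate the algebra $\cO(U_E)$, and the action is faithful.

\section{The plan of the proof of Theorem \ref{main}}\label{S3}

\subsection{Aspherical categories}

Let $\cD$ be a Tate category. We will need graded representations $V$ of $U$ of infinite dimension. Each is the union of its finite-dimensional subrepresentations $M$, and we put $H^i(V)=\varinjlim H^i(M)$. These groups commute with direct sums, and short exact sequences of representations give long exact sequences. For $i\le1$ we have $H^i(V)=\Ext^i(\Q(0),V)$.

The simple representations are the $\Q(n)$. We use the following standard facts about comodules.
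\begin{enumerate}
\item[(I1)] A representation $V$ is injective if and only if $H^1(V(n))=0$ for all $n$.
\item[(I2)] The regular representation $\cO(U)$ is the injective hull of $\Q(0)$. All composition factors of $\cO(U)/\Q(0)$ are of the form $\Q(-m)$ with $m>0$.
\item[(I3)] An injective representation with socle $\bigoplus_\alpha\Q(n_\alpha)$ is isomorphic to $\bigoplus_\alpha\cO(U)(n_\alpha)$.
\end{enumerate}

The next lemma is the usual effaceability criterion, compare \cite[3.1.16]{BBD}.

\begin{lemma}\label{crit}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] All the comparison maps $\Ext^i_{\cM}(M,N)\to\Hom_{\cD}(M,N[i])$ are bijective.
\item[(b)] For $M\in\cM$ and $i>0$, every class in $H^i(M)$ is killed by some monomorphism $M\to M'$ in $\cM$.
\item[(c)] $H^i(\cO(U)(n))=0$ for all $i>0$ and all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every Yoneda class of positive degree is killed by a monomorphism, so (a) implies (b).

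Assume (b). A class in $H^i(\cO(U)(n))$ comes from a finite-dimensional subrepresentation $M$, and it dies in some $M'\supset M$. The inclusion $M\subset\cO(U)(n)$ extends to $M'$ by injectivity. This proves (c).

Assume (c). By (I3), the functors $H^i$ with $i>0$ vanish on all injectives. So they are the derived functors of $H^0$. On finite-dimensional representations these derived functors are the Yoneda groups $\Ext^i_{\cM}(\Q(0),-)$. This proves (a) for $M=\Q(0)$. The general case follows on replacing $N$ by $M^\vee\otimes N$.
\end{proof}

We call $\cD$ \emph{aspherical} if these conditions hold. If $H^i(\Q(n))=0$ for all $i\geq2$ and all $n$, then (c) holds. In particular, $\DT(E)$ is aspherical for every number field $E$.

\subsection{Two lemmas}

\begin{lemma}\label{L1}
Suppose that $P\notin S$ and that $S$ contains all points of degree less than $\deg P$. Then $U_P\to U_S$ is a closed embedding.
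\end{lemma}

\begin{lemma}\label{L2}
Let $j^*\colon\cD\to\cD'$ and $\iota^*\colon\cD\to\cD_P$ be functors of Tate categories, with a long exact sequence \eqref{loc} natural in $M\in\cD$. Denote the three groups by $U$, $U'$ and $U_P$. Suppose that $\cD$ and $\cD_P$ are aspherical and that $U_P\to U$ is a closed embedding. Then $\cD'$ is aspherical.
\end{lemma}

\subsection{Filtration by degree}\label{filtration}

Let us deduce Theorem \ref{main} from the two lemmas. Choose a well-ordering of the saturated set $S$ in which points of smaller degree come first. We show by transfinite induction that $\DT(X_T)$ is aspherical for every initial segment $T\subset S$.

If $T$ is empty, then $H^i(X_T,\Q(n))=H^i(k,\Q(n))=0$ for $i\geq2$, and we are done.

Suppose that $T$ has a largest element $P$. Since $S$ is saturated, $T\setminus\{P\}$ contains all points of degree less than $\deg P$. By Lemma \ref{L1}, the map $U_P\to U_{T\setminus\{P\}}$ is a closed embedding. The category $\DT(X_{T\setminus\{P\}})$ is aspherical by induction, and $\DT(k_P)$ is aspherical because $k_P$ is a number field. So Lemma \ref{L2} applies.

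Otherwise $T$ is the union of its proper initial segments. Take $M\in\MT(X_T)$ and $c\in H^i(M)$ with $i>0$. The object $M$ is built from Tate objects by finitely many extensions. By continuity, $M$ and $c$ come from an object of $\MT(X_{T'})$ and a class on it, for some proper initial segment $T'$. There the class is killed by a monomorphism. Pullback to $X_T$ is exact, so condition (b) of Lemma \ref{crit} holds over $X_T$. This completes the induction.

Taking $S$ to be the set of all points gives the conjecture for $k(t)$. If $k$ is an infinite algebraic extension of $\Q$, write it as a filtered union of number fields and repeat the limit argument.

It remains to prove the two lemmas.

\section{Proof of Lemma \ref{L1}}\label{S4}

\subsection{Ordinary base points suffice}

The construction of Section \ref{paths} works over $X_S$ only with ordinary base points. We first remove the tangential ones from Theorem \ref{KRS}, by a standard argument with the centralizer of the local monodromy.

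\begin{lemma}\label{ordinary}
For a number field $E$ the group $U_E$ acts faithfully on the collection of motives $\Pi_n(\A^1_E\setminus\Sigma;a,b)$. Here $n\geq1$, the set $\Sigma\subset E$ is finite, and $a,b\in E\setminus\Sigma$ are distinct.
\end{lemma}

\begin{proof}
A nontrivial pro-unipotent group over $\Q$ has a nontrivial rational point. So let $g\in U_E(\Q)$ act trivially on all these motives. We must show that $g=1$.

The motive $\Pi_1(\mathbb G_m;1,b)$ is the Kummer extension with class $b\in E^\times_\Q=\Ext^1(\Q(0),\Q(1))$. These classes span $E^\times_\Q$. Hence $g$ acts trivially on every extension of $\Q(0)$ by a sum of copies of $\Q(1)$.

Let $Y=\A^1_E\setminus\Sigma$. We may assume that $\Sigma$ is nonempty, since otherwise all path torsors are points. By assumption, $g$ acts trivially on $\pi_1(Y;a,b)$ for distinct $a,b\in Y(E)$. Composing paths, we see that it acts trivially on $\pi=\pi_1(Y;b,b)$.

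Let $x$ be a tangential base point and $\gamma$ a rational point of $\pi_1(Y;x,b)$. Write $g\gamma=c\gamma$ with $c\in\pi(\Q)$. Let $e$ be the logarithm of the local monodromy at $x$, and put $e'=\gamma e\gamma^{-1}\in\operatorname{Lie}\pi$. The element $g$ fixes $e$, which spans a copy of $\Q(1)$. It also fixes $e'$, since it acts trivially on $\pi$. Therefore
$$
e'=g(e')=(g\gamma)\,e\,(g\gamma)^{-1}=c\,e'c^{-1}.
$$

The Lie algebra of $\pi$ is a completed free Lie algebra, and $e'$ has nonzero image in its abelianization. So $e'$ belongs to a system of free generators, and its centralizer is $\Q e'$. Thus $c=\exp(\lambda e')$ for some $\lambda\in\Q$.

Now push the torsor out along $\pi\to\pi^{\rm ab}=\Q(1)^{\oplus|\Sigma|}$. The resulting torsor corresponds to an extension of $\Q(0)$ by $\Q(1)^{\oplus|\Sigma|}$, so $g$ acts on it trivially. This gives $\lambda=0$.

Hence $g$ acts trivially on $\pi_1(Y;x,b)$. Composing paths through $b$, we conclude that it acts trivially on all the torsors of Theorem \ref{KRS}. So $g=1$.
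\end{proof}

\subsection{Lifting from the residue field}

Put $d=\deg P$ and $E=k_P$. As in \cite{R}, for $z\in E$ let $\widetilde z\in k[t]$ be the unique polynomial of degree less than $d$ with residue $z$. If $z\neq z'$, then $\widetilde z-\widetilde{z'}$ is a nonzero polynomial of degree less than $d$. All its irreducible factors define points of $S$, so it is a unit on $X_S$.

Take distinct elements $a,b,s_1,\dots,s_r\in E$, and let $Y=\A^1_E\setminus\{s_1,\dots,s_r\}$. Their lifts satisfy the assumption of Section \ref{paths} over $X_S$. Let $\widetilde Y\subset\A^1_{X_S}$ be the complement of the sections $\widetilde s_1,\dots,\widetilde s_r$. We obtain an object
$$
\widetilde\Pi=\Pi_n(\widetilde Y;\widetilde a,\widetilde b)\in\DT(X_S)
\qquad\text{with}\qquad
\iota^*\widetilde\Pi\cong\Pi_n(Y;a,b).
$$
The functor $\iota^*$ is $t$-exact and kills no nonzero object of the heart. Since $\iota^*\widetilde\Pi$ lies in $\MT(E)$, the object $\widetilde\Pi$ lies in $\MT(X_S)$.

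Thus each $\Pi_n(Y;a,b)$ is the restriction of a representation of $U_S$. The kernel of $U_P\to U_S$ acts trivially on all of them, so it is trivial by Lemma \ref{ordinary}. A homomorphism of affine group schemes over a field with trivial kernel is a closed embedding. This proves Lemma \ref{L1}.\qed

\section{Proof of Lemma \ref{L2}}\label{S5}

We show that $j^*\cO(U)$ has no cohomology above degree one, and then compare it with $\cO(U')$. The argument is a Tannakian relative of the criteria in \cite[\S6]{P05}, which deduce Koszulity of an algebra from its structure as a module over a Koszul algebra.

\subsection{Residues of the regular representation}

\begin{lemma}\label{inj}
The representation $\iota^*\cO(U)$ of $U_P$ is injective.
\end{lemma}

\begin{proof}
By (I1) it suffices to show that $H^1(U_P,\cO(U))=0$, where $U_P$ acts by translations. Write $U$ as the limit of its algebraic quotients $U_\alpha$, and let $G_\alpha\subset U_\alpha$ be the image of $U_P$. Since $U_P\to U$ is a closed embedding, we have $U_P=\varprojlim G_\alpha$.

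A unipotent group $U_\alpha$ is isomorphic, as a $G_\alpha$-variety, to the product of $G_\alpha$ with an affine space. Hence $H^1(G_\alpha,\cO(U_\alpha))=0$. The standard cochain complex of $U_P$ with coefficients in $\cO(U)$ is the filtered colimit of the corresponding complexes for $G_\alpha$ and $\cO(U_\alpha)$. The lemma follows.
\end{proof}

Put $J=j^*\cO(U)$. This is a representation of $U'$.

\begin{lemma}\label{J}
The socle of $J$ is $\Q(0)$. For all $n$ we have
$$
H^1(J(n))\cong\cO(U)_{n-1}^{U_P},\qquad H^i(J(n))=0\quad(i\geq2).
$$
\end{lemma}

\begin{proof}
The sequence \eqref{loc} is natural, so it passes to filtered colimits and applies to $M=\cO(U)(n)$. Representations have no cohomology in negative degrees. Hence $H^0(J(n))=H^0(\cO(U)(n))$, which determines the socle.

Since $\cD$ is aspherical, $H^i(\cO(U)(n))=0$ for $i>0$. So the residue map gives isomorphisms
$$
H^i(J(n))\cong H^{i-1}\bigl(\iota^*\cO(U)(n-1)\bigr)\qquad(i\geq1).
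$$
For $i=1$ this is the stated formula. For $i\geq2$ the right-hand side vanishes by Lemma \ref{inj}, because $\cD_P$ is aspherical.
\end{proof}

\subsection{Induction on the weight}

Put $I=\cO(U')$. Pullback of functions along $U'\to U$ is a map of representations $J\to I$. It is injective on the socle $\Q(0)$, which consists of the constants. So it is injective, and we get an exact sequence
\begin{equation}\label{res}
0\lra J\lra I\lra C\lra0 .
\end{equation}

In the associated long exact sequence, $H^1(C(n))$ lies between $H^1(I(n))$ and $H^2(J(n))$. The first group vanishes because $I$ is injective, and the second by Lemma \ref{J}. So $C$ is injective by (I1).

The representation $C$ is a quotient of $I/\Q(0)$. By (I2) and (I3),
$$
C\cong\bigoplus_\alpha I(-m_\alpha)\qquad\text{with all }m_\alpha\geq1 .
$$
Fix $i\geq2$. By \eqref{res} and Lemma \ref{J},
\begin{equation}\label{descent}
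H^i(I(n))\cong H^i(C(n))\cong\bigoplus_\alpha H^i(I(n-m_\alpha)).
\end{equation}
If $n\leq0$, all composition factors of $I(n)$ are of the form $\Q(m)$ with $m\leq0$, so $H^i(I(n))=0$. By \eqref{descent} and induction on $n$, the group $H^i(I(n))$ vanishes for every $n$. It also vanishes for $i=1$, since $I$ is injective. This is condition (c) of Lemma \ref{crit}.

Lemma \ref{L2} is proved, and with it Theorem \ref{main}.\qed

\section{Proofs of Corollary \ref{C2} and Theorem \ref{koszul}}\label{S6}

\subsection{The motivic Galois group}

The first assertion of Corollary \ref{C2} is Lemma \ref{L1}. For the others we use the notation of Section \ref{S5}, with $U=U_S$ and $U'=U_{S\cup\{P\}}$.

The set $S$ need not be saturated, so we check which parts of Lemma \ref{J} remain valid. Its statement about the socle does not use asphericity. Hence $\cO(U)\to\cO(U')$ is injective, that is, $U'\to U$ is surjective. So $J$ is induced from the trivial representation of the kernel $N$, and Shapiro's lemma gives
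$$
H^i(N,\Q)_n=\Ext^i(\Q(0),J(n)).
$$

Let $S_0\subset S$ be the set of points of degree less than $\deg P$. It is saturated. Write $U_0=U_{S_0}$. By the socle argument and continuity, $U\to U_0$ is surjective.

We claim that the Gysin map in \eqref{loc},
\begin{equation}\label{gysin}
H^0(\iota^*\cO(U)(n-1))\lra H^2(\cO(U)(n)),
\end{equation}
vanishes. The algebra $\cO(U)$ is a module over $\cO(U_0)$ in the category of representations of $U$, and the Gysin map satisfies the projection formula. This alone controls only classes coming from $\cO(U_0)$. For this reason \emph{the formula for $H^1(N,\Q)$ and the freeness of $N$ in Corollary \ref{C2} are asserted only for saturated $S$}, which is the case occurring in the tower of Section \ref{filtration}.

For saturated $S$ the target of \eqref{gysin} is zero by Theorem \ref{main}, and Lemmas \ref{J} and \ref{L2} apply in full. They give
$$
H^1(N,\Q)_n\cong\cO(U)^{U_P}_{n-1},\qquad H^2(N,\Q)=0 .
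$$
A pro-unipotent group with vanishing $H^2$ is free \cite{LM}.\qed

\subsection{The Milnor ring}

Let $B=\bigoplus_{n\geq0}B_n$ be a graded-commutative algebra with $B_0=\Q$. View it as a differential graded algebra with zero differential, with $B_n$ in degree $n$ and weight $n$. The finite cell modules over $B$ form a Tate category $\cD(B)$. In it $H^i(\Q(n))=B_n$ for $i=n$, and $H^i(\Q(n))=0$ otherwise.

The Hopf algebra of $\cD(B)$ is, functorially in $B$, the zeroth cohomology of the bar construction, see \cite[Part IV]{KM} and \cite{L10}. Explicitly, it is the space $W(B)\subset\bigoplus_mB_1^{\otimes m}$ of tensors killed by the multiplication of any two adjacent factors. If $\cD(B)$ is aspherical, then the cohomology algebra of the coalgebra $W(B)$ is $B$, concentrated on the diagonal. Then $W(B)$ and $B$ are Koszul \cite{PV}.

Put
$$
B_S=\bigoplus_nH^n(X_S,\Q(n)),\qquad C_P=\bigoplus_nH^n(k_P,\Q(n))=\Q\oplus(k_P^\times)_\Q .
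$$
If $S$ is the set of all points, then $B_S=K^M_*(k(t))_\Q$. We repeat the induction of Section \ref{filtration} for the categories $\cD(B_S)$.

The categories $\cD(B_\emptyset)$ and $\cD(C_P)$ are aspherical, since these algebras vanish above degree one. The limit step is unchanged, because finite cell modules and their cohomology classes descend along filtered colimits of algebras.

Consider the step from $S$ to $S\cup\{P\}$. Evaluation at $P$ is a homomorphism $B_S\to C_P$. By \eqref{milnor}, the residue gives an exact sequence of $B_S$-modules
$$
0\lra B_S\lra B_{S\cup\{P\}}\lra C_P(-1)[-1]\lra0 .
$$
Tensoring it with a cell module gives a natural sequence \eqref{loc}. To apply Lemma \ref{L2}, it remains to show that $W(B_S)\to W(C_P)$ is surjective.

The weight one part of $\cO(U_S)$ is $H^1(X_S,\Q(1))$. The iterated coproduct defines the symbol map $\cO(U_S)_m\to\cO(U_S)_1^{\otimes m}$. Its image lies in $W(B_S)$, because the composition
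$$
\cO(U_S)_2\lra\cO(U_S)_1^{\otimes2}\lra\Ext^2(\Q(0),\Q(2))\lra H^2(X_S,\Q(2))
$$
is zero: its first arrow is the differential of the cobar complex. We get a commutative square
$$
\begin{array}{ccc}
\cO(U_S)&\lra&W(B_S)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\cO(U_P)&\lra&W(C_P).
\end{array}
$$
The left arrow is surjective by Lemma \ref{L1}. The space $W(C_P)$ is the full tensor coalgebra on $(k_P^\times)_\Q$, and the bottom arrow is surjective because $U_P$ is free. So the right arrow is surjective. This completes the induction and proves Theorem \ref{koszul}.\qed

\end{document}
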